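\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\title[Prescribed corners of the stable norm]{Integrable metrics on the two-torus with prescribed corners of the stable norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every set of rational directions is the set of corners of the stable norm of a smooth metric on the two-torus. The metric can be chosen in any conformal class and with integrable geodesic flow. We also prove that every Liouville metric is a limit of real analytic integrable metrics which are not Liouville.
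\end{abstract}

\maketitle

\section{Introduction}

The stable norm of a periodic Riemannian metric describes its geometry at large scales. It is equivalent to the minimal average action of Aubry--Mather theory, and dual to the effective Hamiltonian of periodic homogenization. The question of which norms arise in this way is largely open, see \cite{BIK}, \cite{JTY}. This paper determines where such a norm can be singular, for smooth metrics in two dimensions.

Let $g$ be a smooth metric on $T=\R^2/\Gamma$, and let $d$ be the distance of its lift to $\R^2$. The stable norm is $\|y\|=\lim_{t\to\infty}d(0,ty)/t$. A \emph{direction} is a line through the origin, and it is \emph{rational} if it contains a nonzero vector of $\Gamma$. Let $\cC(g)$ be the set of \emph{corners}, that is, of directions along which the stable norm is not differentiable. By work of Mather \cite{Ma} and Bangert \cite{Ba} all corners are rational, and a rational direction fails to be a corner exactly when the shortest closed geodesics in that direction foliate $T$. Thus $\cC(g)$ records which resonant invariant tori of the flat metric have been destroyed. It is empty only for flat metrics \cite{Ba}, and for a generic metric it contains every rational direction.

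Between these extremes lie the \emph{Liouville metrics}, which in suitable Euclidean coordinates have the form
\[
(U_1(x_1)+U_2(x_2))(dx_1^2+dx_2^2).
\]
They have at most two corners, and their geodesic flows are integrable. We call a metric \emph{integrable} if its geodesic flow on the unit circle bundle $ST$ has a smooth first integral whose differential is nonzero on an open dense set. We call it \emph{Bott integrable} if there is a nonconstant integral which is a Morse--Bott function.

Our main theorem says that rationality is the only restriction on the corners, even among integrable metrics.

\begin{thm}\label{thm:main}
Let $g_0$ be a smooth Liouville metric on $T$, possibly flat, and let $R$ be any set of rational directions containing $\cC(g_0)$. Every $C^\infty$ neighborhood of $g_0$ contains an integrable metric $g$, conformal to $g_0$, with $\cC(g)=R$. If $R$ is finite, then $g$ can be chosen real analytic and Bott integrable.
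\end{thm}

Polyhedral unit balls have been realized by Babenko and Balacheff \cite{BB} in dimensions at least three, and by Jing, Tran and Yu \cite{JTY} for two dimensional metrics of low regularity. They cannot occur for a smooth two-torus, whose stable norm is strictly convex. We know of no published example of a smooth metric on $T$ whose number of corners is finite and larger than two.

A folklore conjecture asserts that every integrable metric on $T$ is Liouville. Its local version, for metrics near a given Liouville metric, is the analog of the local Birkhoff conjecture for billiards, see \cite{KS}, \cite{He}. Taking for $R$ a finite set with at least three elements, we see that the local version fails at \emph{every} Liouville metric, and that the conjecture fails in every conformal class.

The closest earlier result in this direction is due to Corsi and Kaloshin \cite{CK}, whose analytic non-Liouville example is integrable in a cone of the phase space. On the side of rigidity, Kozlov and Denisova \cite{KD} and Bialy and Mironov \cite{BM} obtained results on integrals which are polynomial in the momenta. Henheik \cite{He} proved that large classes of deformations $(U_1+U_2+\eps V)|dx|^2$ are Liouville if they preserve the rational tori which resonate with $V$. The next theorem shows that a trigonometric polynomial meets no obstruction at the flat metric, once finitely many tori may break and terms of higher order in $\eps$ are allowed.

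\begin{thm}\label{thm:tangent}
Let $V$ be a nonconstant real trigonometric polynomial on $T$. There is a function $\sigma_\eps(x)=\eps V(x)+O(\eps^2)$, real analytic in $(\eps,x)$, such that for small $\eps>0$ the metric $e^{2\sigma_\eps}|dx|^2$ has a smooth first integral whose critical set consists of finitely many closed orbits.
\end{thm}

In dimension three, Butler \cite{Bu} and Bolsinov and Taimanov \cite{BT} found analytic metrics which are smoothly but not analytically integrable. The same phenomenon occurs on surfaces.

\begin{thm}\label{thm:nonanalytic}
Every $C^\infty$ neighborhood of a flat metric on $T$ contains a real analytic Bott integrable metric, conformal to it, which has no nonconstant real analytic first integral on $ST$.
\end{thm}

The method comes from the work of Salo and Uhlmann \cite{SU} on the attenuated ray transform. They solve a transport equation by an integrating factor which is holomorphic in the angular variable. We prescribe such a factor and solve for the metric. This leads to the L\"owner type equations of Gibbons and Tsarev \cite{GT} and to Tsarev's generalized hodograph method \cite{Ts}. Systems of this kind were connected with geodesic flows by Bialy and Mironov, see \cite{BM}. They were used by Pavlov and Tsarev \cite{PT} to describe polynomial integrals locally, and in \cite{ABM} to deform Liouville metrics into integrable magnetic flows. Our main task is to make the local solutions doubly periodic.

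For infinite $R$ our metrics are only smooth, and we do not claim that the regular set of the integral has full measure. We also do not address the classification of metrics with polynomial integrals.

Section \ref{sec:prelim} collects background material, and Section \ref{sec:strategy} describes the idea of the construction. The equations for the integrating factor are studied in Section \ref{sec:factors}. In Section \ref{sec:periodic} we find conditions under which they define a metric on $T$, and in Section \ref{sec:opening} we solve these conditions. The three theorems are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Analytic means real analytic. A function on a closed box is analytic if it extends analytically to a neighborhood.

\subsection{Geodesic vector field}
Put $v(\theta)=(\cos\theta,\sin\theta)$ and $n(\theta)=(-\sin\theta,\cos\theta)$. For $g=e^{2\sigma}|dx|^2$ we identify $ST$ with $T\times\R/2\pi\Z$ by means of the unit vectors $e^{-\sigma}v(\theta)$. The geodesic vector field $X$ is given by
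\begin{equation}\label{eq:X}
e^\sigma X=v(\theta)\cdot\nabla_x+(n(\theta)\cdot\nabla\sigma)\,\partial_\theta .
\end{equation}

\subsection{Corners}
Let $\Gamma^*=\{k\,;\,k\cdot\Gamma\subset\Z\}$. A rational direction can be written as $\R h$ with $h\in\Gamma$ primitive, or as $k^\perp$ with $k\in\Gamma^*$ primitive. The quantity
\[
D_h(g)=\max_x d(x,x+h)-\min_x d(x,x+h)
\]
is continuous in $g$. It vanishes exactly when every point lies on a shortest closed geodesic of class $h$. The theorem of \cite{Ba} quoted above states that
\begin{equation}\label{eq:corners}
\cC(g)=\{\R h\,;\,h\in\Gamma\text{ primitive},\ D_h(g)>0\}.
\end{equation}

The class of a continuous closed $1$-form $p$ is the vector $P$ with $\int_\gamma p=P\cdot\gamma$ for $\gamma\in\Gamma$. If $|p|_g=1$, every loop of class $h$ has length at least $P\cdot h$. Equality holds exactly when the unit tangent of the loop is dual to $p$, and we then say that $p$ \emph{calibrates} the loop.

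\subsection{Darboux systems}
Consider a system
\begin{equation}\label{eq:darboux}
\partial_iY_j=\Phi(Y_i,Y_j),\qquad i\ne j,
\end{equation}
for vector functions $Y_1,\dots,Y_N$ of $s\in\R^N$, where $\Phi$ is analytic on an open set. The \emph{data} of a solution are the functions $Y_j(te_j)$. The system is \emph{compatible} if, for distinct $i,j,k$, the expressions it gives for $\partial_i\partial_jY_k$ and $\partial_j\partial_iY_k$ agree identically. Darboux's theorem \cite[Livre III, Chapitre I]{Da} states that a compatible system with analytic data has a solution near $0$. We need a version on a fixed box.

\begin{lemma}\label{lem:darboux}
Let \eqref{eq:darboux} be compatible, and let $Q$ be a product of compact intervals containing $0$. A continuous solution on $Q$ is determined by its data. The set of continuous data which admit a solution is open, and the solution depends analytically on the data in the supremum norms. If the data are jointly analytic in $t$ and finitely many parameters, then the solution is jointly analytic in $s$ and the parameters.
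\end{lemma}

\begin{proof}
Join $s_je_j$ to $s$ by changing the coordinates $s_i$, $i\neq j$, one at a time in increasing order of $i$. Integration along these paths gives an equation $Y=Y^0+\mathcal V(Y)$, where $Y^0$ is given by the data and $\mathcal V$ is analytic on an open subset of $C(Q)$. The function $|s|_1=\sum|s_i|$ grows at unit speed along the paths. Hence, in the norm $\sup e^{-A|s|_1}|Y(s)|$, the derivative and the Lipschitz constant of $\mathcal V$ are $O(1/A)$ on functions with values in a given compact set. Taking $A$ large and using the implicit function theorem, we obtain uniqueness, openness and analytic dependence for the integral equation.

For $\tau\in Q$, the function $t\mapsto Y(\tau_1t_1,\dots,\tau_Nt_N)$ solves the same integral equation on $[0,1]^N$, with rescaled data and a factor $\tau_i$ in the $i$th integrand. If the data are analytic, this solution depends analytically on $\tau$ and the parameters. Evaluation at $t=(1,\dots,1)$ shows that $Y$ is analytic. It agrees near $0$ with Darboux's solution, so it satisfies \eqref{eq:darboux} on $Q$. For continuous data, \eqref{eq:darboux} follows by polynomial approximation.
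\end{proof}

\section{Strategy of proof}\label{sec:strategy}

This section is motivation, and the proofs do not depend on it.

\subsection*{Integrating factors as first integrals}
A holomorphic integrating factor for $X+a$, in the sense of \cite{SU}, is a solution of $X\omega=-a$ which extends to a bounded holomorphic function of $\theta$ for $\operatorname{Im}\theta>0$. As in \cite{PSU}, one may take for $a$ a connection form. We choose $a=X\theta$, so that $\lambda=\theta+\omega$ satisfies $X\lambda=0$. On a closed surface such a factor cannot be expected for a general metric, since it produces a first integral. We therefore treat the metric as the unknown.

Suppose that $\theta\mapsto\lambda(x,\theta)$ maps the upper half plane conformally onto the half plane with $N$ slits removed, the slits being repeated with period $\pi$. Let the slits lie on fixed curves, and let only their lengths, measured by parameters $s_j$, depend on $x$. L\"owner's equation then reads
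\[
\partial_j\lambda+u_j\cot(\theta-\theta_j)\,\partial_\theta\lambda=0,
\]
where $\theta_j$ is the preimage of the $j$th tip. By \eqref{eq:X}, this implies $X\lambda=0$ provided that $u_j=\partial_j\sigma$ and that $s_j$ is constant in the direction $v(\theta_j)$. Real boundary values of $\lambda$ label invariant graphs over $T$, while each slit produces a resonance zone and a corner.

\subsection*{Periodicity}
The hodograph method gives local solutions $s_j(x)$. To descend to $T$, the level curves of $s_j$ must close up in a prescribed rational direction. We achieve this by adjusting the shapes of the slits. When a new slit has length zero, its equation can be solved because of the twist property of the geodesic flow. Slits can therefore be added one after another, much as one opens gaps in the spectrum of a periodic Schr\"odinger operator.

\section{Holomorphic integrating factors}\label{sec:factors}

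Let $Y_j=(\theta_j,u_j,w_j)$ be real functions of $s\in\R^N$, with $\theta_i-\theta_j\notin\pi\Z$ for $i\ne j$. Define
\[
c_j(\theta)=u_j\cot(\theta-\theta_j),\qquad b_j(\theta)=\frac{u_jw_j}{\sin(\theta-\theta_j)},
\]
and the vector fields
\[
L_j=\partial_j+c_j\partial_\theta,\qquad \tilde L_j=\sin(\theta-\theta_j)L_j .
\]
Primes on $c_j$ and $b_j$ denote derivatives in $\theta$. From now on \eqref{eq:darboux} stands for the system
\begin{gather}
\partial_i\theta_j=c_i(\theta_j),\qquad \partial_iu_j=2u_jc_i'(\theta_j), \label{eq:GT}\\
\partial_iw_j=b_i'(\theta_j)-(c_i'(\theta_j)+u_i)w_j. \label{eq:w}
\end{gather}
Since $\partial_iu_j=-2u_iu_j/\sin^2(\theta_i-\theta_j)$ is symmetric, there is a function $\sigma(s)$ with $\partial_j\sigma=u_j$ and $\sigma(0)=0$. If $u_j$ is positive or zero on its axis, then it is so everywhere. The system \eqref{eq:w} is linear in $w$. Both systems are invariant under substitutions $s_j=f_j(\varphi_j)$, with $u_j$ replaced by $f_j'u_j$. Here $f_j$ need not be monotone.

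The following proposition describes the common first integrals of the $L_j$ for real $\theta$. We write $Q=[0,1]^N$.

\begin{prop}\label{prop:leaves}
Let $(\theta_j,u_j)$ be an analytic solution of \eqref{eq:GT} on $Q$ with all $u_j>0$, and let $\Lambda=\R\setminus\bigcup_j(\theta_j(0)+\pi\Z)$.
\begin{enumerate}
\item For $\lambda\in\Lambda$, the equations $\partial_j\vartheta=c_j(\vartheta)$, $\vartheta(0,\lambda)=\lambda$ have an analytic solution on $Q$, with $\vartheta-\theta_j\notin\pi\Z$ for all $j$. We call its graph a \emph{leaf}. The function $J=\partial_\lambda\vartheta$ is positive, and $\partial_jJ=c_j'(\vartheta)J$.
\item There are $\delta>0$ and analytic functions $q_j$ with values in $(-\delta,1]$, defined on relatively open subsets of $Q\times\R$ and annihilated by all $\tilde L_i$. The set $\{q_j=c\}$ consists of two graphs $\theta=\theta_j^\pm(s,c)$ over $\{s_j\ge c\}$, continuous in $(s,c)$, with
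\[
\theta_j-\pi<\theta_j^-\le\theta_j\le\theta_j^+<\theta_j+\pi
\]
and equality exactly where $s_j=c$. One has $\partial_\theta q_j\ne0$ for $\theta\ne\theta_j$, and
\begin{equation}\label{eq:q}
q_j=s_j-\frac{(\theta-\theta_j)^2}{2u_j}+O(|\theta-\theta_j|^3).
\end{equation}
\item For $c<0$ these graphs are leaves. The complement of the union of all leaves is the disjoint union of the \emph{zones} $\{q_j\ge0\}$ and their translates by $\pi\Z$ in $\theta$.
\end{enumerate}
\end{prop}

We first verify the integrability conditions. As in \cite{SU}, the point is that a function which extends boundedly and holomorphically to both sides of the circle is independent of the angle.

\begin{lemma}\label{lem:commute}
Equations \eqref{eq:GT} imply $[L_i,L_j]=0$. The system \eqref{eq:GT}--\eqref{eq:w} is compatible. For every $x\in\R^2$, the functions $w_j=x\cdot n(\theta_j)$ solve \eqref{eq:w}.
\end{lemma}

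\begin{proof}
Consider
\[
E=L_ic_j-L_jc_i,\qquad B=(L_i+u_i)b_j-(L_j+u_j)b_i,
\]
where $\partial_iY_j$ and $\partial_jY_i$ are substituted from the system. These are meromorphic in $\theta$, with $E(\theta+\pi)=E(\theta)$ and $B(\theta+\pi)=-B(\theta)$. Both tend to zero as $\operatorname{Im}\theta\to\pm\infty$, the first because $\partial_iu_j=\partial_ju_i$. Their only possible poles modulo $\pi$ are $\theta_i$ and $\theta_j$. The double poles at $\theta_j$ cancel since $\partial_i\theta_j=c_i(\theta_j)$. The residues there are
\[
\partial_iu_j-2u_jc_i'(\theta_j)\quad\text{and}\quad
\partial_i(u_jw_j)+(u_i-c_i'(\theta_j))u_jw_j-u_jb_i'(\theta_j),
\]
and both vanish. The same holds at $\theta_i$. Liouville's theorem gives $E=B=0$, and in particular $[L_i,L_j]=E\partial_\theta=0$.

The equations for a third unknown $Y_k=(\theta,u,w)$ say that its graph is tangent to the vector fields
\[
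\hat L_i=L_i+2uc_i'\partial_u+(b_i'-(c_i'+u_i)w)\partial_w .
\]
Compatibility follows from
\[
[\hat L_i,\hat L_j]=E\partial_\theta+2uE'\partial_u+(B'-E'w)\partial_w=0.
\]
The last assertion follows by substituting
\begin{equation}\label{eq:n}
n(\theta_i)=\cos(\theta-\theta_i)n(\theta)+\sin(\theta-\theta_i)v(\theta)
\end{equation}
with $\theta=\theta_j$ into \eqref{eq:w}.
\end{proof}

Thus Lemma \ref{lem:darboux} applies. Given a solution of \eqref{eq:GT} on a box, \eqref{eq:w} is solvable there for small data, and hence for all data by linearity.

\begin{proof}[Proof of Proposition \ref{prop:leaves}]
Let $\Sigma$ be the union of the hypersurfaces $\theta=\theta_i(s)+m\pi$, $m\in\Z$. A forward trajectory of $L_j$ starting outside $\Sigma$ cannot reach those with $i\ne j$, because $L_j$ is tangent to them. It cannot approach those with $i=j$, because $c_j$ tends to $+\infty$ just above them and to $-\infty$ just below. So it exists, outside $\Sigma$, until $s_j=1$. These flows commute, and composing them gives $\vartheta$. Differentiation in $\lambda$ completes the proof of (1).

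For (2), enlarge the range of $s_j$ to $(-\delta,1+\delta)$. On $\{\theta=\theta_j\}$ the analytic vector field $\tilde L_j$ equals $u_j\partial_\theta$, so it is transversal to this hypersurface. The trajectory through a point of the hypersurface with $s_j=c$ consists of two forward trajectories of $L_j$, one on each side, and they never meet $\Sigma$ again. Setting $q_j=c$ on it defines an analytic function on an open set, with $\tilde L_jq_j=0$ and $(\partial_jq_j,\partial_\theta q_j)\ne0$. This gives the description of the level sets and of the zeros of $\partial_\theta q_j$, and also \eqref{eq:q}.

Let $i\ne j$. The function $L_iq_j$ vanishes on $\{\theta=\theta_j\}$, since $L_i$ is tangent to this set and $q_j=s_j$ there. By Lemma \ref{lem:commute} it is annihilated by $\tilde L_j$. Hence it vanishes identically.

For $c<0$ the graphs $\theta_j^\pm(\cdot,c)$ are defined on all of $Q$ and tangent to all $L_i$, so they are leaves. Letting $c\to0$, we see that the increasing function $\lambda\mapsto\vartheta(s,\lambda)$ has the one-sided limits $\theta_j^\pm(s,0)$ at $\theta_j(0)$. This proves (3).
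\end{proof}

\section{Periodic solutions and integrability}\label{sec:periodic}

\begin{definition}
A \emph{configuration} consists of the following objects, indexed by $1\le j\le N$, where $N=0$ is allowed:
\begin{itemize}
\item pairwise nonparallel primitive vectors $k_j\in\Gamma^*$;
\item analytic $1$-periodic functions $f_j$ with $f_j(\R)=[0,1]$ and $f_j(0)=0$;
\item real numbers $a_j,\kappa_j$ and real functions $\Theta_j,\mu_j\in C([0,1])$.
\end{itemize}
We require that \eqref{eq:GT} has a solution on $Q$ with data $(\Theta_j,a_j)$. The configuration is \emph{positive} if all $a_j>0$.
\end{definition}

Pull this solution back to $\varphi\in\R^N$ by $s=f(\varphi)=(f_j(\varphi_j))_j$. Let $w$ be the solution of \eqref{eq:w} on $\R^N$ with data
\[
w_j(te_j)=(t+\kappa_j)\mu_j(f_j(t)).
\]
Following \cite{Ts}, we will determine $\varphi$ as a function of $x$ from the equations
\[
Z_j(x,\varphi):=w_j(\varphi)-x\cdot n(\theta_j(f(\varphi)))=0,\qquad 1\le j\le N.
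\]
Write $K\gamma=(k_j\cdot\gamma)_j\in\Z^N$ for $\gamma\in\Gamma$. We want $Z$ to be invariant under $(x,\varphi)\mapsto(x+\gamma,\varphi+K\gamma)$.

For $i\ne j$, consider \eqref{eq:GT}--\eqref{eq:w} in the two variables $(t,r)=(\varphi_i,s_j)\in[0,1]^2$, with data
\begin{equation}\label{eq:pair}
\begin{aligned}
Y_i(t,0)&=\big(\Theta_i(f_i(t)),\,a_if_i'(t),\,(t+\kappa_i)\mu_i(f_i(t))\big),\\
Y_j(0,r)&=(\Theta_j(r),\,a_j,\,0).
\end{aligned}
\end{equation}
Let $M_{ij}(r)$ be the third component of $Y_j(1,r)$, and define
\[
\cF_j=\mu_jk_j+\sum_{i\ne j}M_{ij}k_i-n(\Theta_j)\in C([0,1];\R^2).
\]

\begin{lemma}\label{lem:monodromy}
For $\gamma\in\Gamma$, the function
\[
\Delta^\gamma(\varphi)=Z(x+\gamma,\varphi+K\gamma)-Z(x,\varphi)
\]
is the solution of \eqref{eq:w} on $\R^N$ with data $\gamma\cdot\cF_j(f_j(t))$.
\end{lemma}

\begin{proof}
Let $m^i$ solve \eqref{eq:w} on $Q$, with data $\mu_i$ on the $i$th axis and $M_{ij}$ on the $j$th axis for $j\ne i$. We claim that
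\begin{equation}\label{eq:mono}
w(\varphi+e_i)-w(\varphi)=m^i(f(\varphi)).
\end{equation}
Both sides solve \eqref{eq:w}, whose coefficients are periodic in $\varphi$, and their data agree on the $i$th axis.

To compare the data on the $j$th axis, restrict to the $(\varphi_i,\varphi_j)$ plane. Split $(w_i,w_j)$ into a solution with zero data on the $i$th axis and a solution with zero data on the $j$th axis. By uniqueness the first is the pullback of a solution in the variables $(s_i,\varphi_j)$. It is therefore periodic in $\varphi_i$ and contributes nothing. The second is, for $0\le\varphi_i\le1$, the pullback of the solution with data \eqref{eq:pair}. It contributes $M_{ij}(f_j(\varphi_j))$, which proves \eqref{eq:mono}.

The right side of \eqref{eq:mono} is $\Z^N$-periodic. Consequently
\[
\Delta_j^\gamma=\Big(\sum_i(k_i\cdot\gamma)m^i_j-\gamma\cdot n(\theta_j)\Big)\circ f,
\]
and the result follows from the last assertion of Lemma \ref{lem:commute}.
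\end{proof}

\begin{definition}
A configuration is \emph{periodic} if $\Theta_j,\mu_j$ are analytic, all $\cF_j$ vanish, and a continuous map $\varphi:\R^2\to\R^N$ is given such that
\[
\varphi(x+\gamma)=\varphi(x)+K\gamma,\qquad Z(x,\varphi(x))=0,\qquad \frac{\partial Z_j}{\partial\varphi_j}(x,\varphi(x))>0.
\]
We then put $s(x)=f(\varphi(x))$, and associate with the configuration the metric $g=e^{2\sigma(s(x))}|dx|^2$ on $T$.
\end{definition}

For fixed $x$ the function $Z$ solves \eqref{eq:w}, so its Jacobian in $\varphi$ is diagonal where $Z=0$. Hence $\varphi$ and $g$ are analytic, and
\begin{equation}\label{eq:dphi}
d\varphi_j=\rho_j\,n(\theta_j)\cdot dx,\qquad\rho_j>0.
\end{equation}
Thus $\varphi_j:T\to\R/\Z$ is a fibration. Its fibers are circles tangent to $v(\theta_j)$, whose homology class spans $k_j^\perp$. Combining \eqref{eq:X} and \eqref{eq:dphi}, we obtain
\begin{equation}\label{eq:XL}
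e^\sigma X\big(F(s(x),\theta)\big)=\sum_j\rho_jf_j'(\varphi_j)\,\tilde L_jF
\end{equation}
for every smooth function $F(s,\theta)$.

Suppose that the configuration is also positive. By \eqref{eq:XL}, each leaf gives an invariant torus $T_\lambda=\{\theta=\vartheta(s(x),\lambda)\}$ in $ST$. Put
\[
p_\lambda=e^\sigma v(\vartheta)\cdot dx .
\]
By \eqref{eq:n} one has $\partial_j(e^\sigma v(\vartheta))=e^\sigma u_jn(\theta_j)/\sin(\vartheta-\theta_j)$, so \eqref{eq:dphi} shows that $p_\lambda$ is closed. Let $P(\lambda)$ be its class, and note that $P(\lambda+\pi)=-P(\lambda)$. The derivative $p_\lambda'=e^\sigma Jn(\vartheta)\cdot dx$ in $\lambda$ is a nowhere vanishing closed form, whose kernel is tangent to the geodesics of $T_\lambda$. Integrating $p'_\lambda\wedge p''_\lambda=e^{2\sigma}J^3dx_1\wedge dx_2$ over $T$ gives the twist property
\begin{equation}\label{eq:twist}
\det(P'(\lambda),P''(\lambda))>0.
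\end{equation}

\begin{prop}\label{prop:dynamics}
Let $g$ be the metric of a positive periodic configuration.
\begin{enumerate}
\item If $N\ge1$, there is a smooth first integral whose critical set consists of finitely many closed orbits. It is Morse--Bott if all $f_j$ are Morse functions.
\item Every rational direction other than $k_1^\perp,\dots,k_N^\perp$ equals $P'(\lambda)^\perp$ for some $\lambda\in\Lambda$.
\item $\cC(g)=\{k_1^\perp,\dots,k_N^\perp\}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Decrease $\delta$ if necessary and extend $q_j$ with period $\pi$ in $\theta$. By \eqref{eq:q}, there is a smooth function $F_0$ on $\R/2\pi\Z$ which equals $\pm(1+q_j(0,\cdot))$ near the $2N$ points $\theta_j(0)$, $\theta_j(0)+\pi$, with signs alternating around the circle, and which has no other critical points. Define $F=F_0(\lambda)$ on the leaves and $F=\pm(1+q_j)$ near the zones. These definitions agree by Proposition \ref{prop:leaves}, and \eqref{eq:XL} shows that $F(s(x),\theta)$ is a smooth first integral.

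The derivative $\partial_\theta F$ vanishes only where $\theta\equiv\theta_j$ modulo $\pi$, and there $F=\pm(1+f_j(\varphi_j))$. The critical set is therefore the finite union of the circles
\[
\theta\equiv\theta_j\pmod\pi,\qquad f_j'(\varphi_j)=0.
\]
It is invariant, so these circles are orbits. They are nondegenerate by \eqref{eq:q} if $f_j$ is Morse. In particular $C_j=\{\varphi_j=0\}\subset T$ is a closed geodesic.

(2) Let $\R h$ be such a direction, and take a closed geodesic of class $h$. Its lift to $ST$ lies in a torus $T_\lambda$ or in the preimage of a zone. The geodesic meets each $C_j$, since their classes are not parallel. Over $C_j$ one has $s_j=0$, so the $j$th zones contain only vectors tangent to $C_j$. As the geodesic is different from $C_j$, it lies in no zone. Hence it lies in some $T_\lambda$, and integrating $p_\lambda'$ along it gives $P'(\lambda)\cdot h=0$.

(3) In the situation of (2), the form $p_\lambda'$ defines a fibration of $T$ by closed geodesics of class $h$. They are calibrated by $p_\lambda$, so $D_h(g)=0$.

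Now let $h$ be the class of $C_j$, oriented by $v(\theta_j)$. The two forms $e^\sigma v(\theta_j^\pm(s(x),0))\cdot dx$ are uniform limits of closed forms, and both calibrate $C_j$. They therefore calibrate every shortest loop of class $h$. Since they differ wherever $s_j>0$, all such loops lie in $\{s_j=0\}$. Thus $D_h(g)>0$, and we conclude by \eqref{eq:corners}.
\end{proof}

\section{Adding corners}\label{sec:opening}

Fix $k_j,f_j,\kappa_j$. By Lemma \ref{lem:darboux}, $\cF=(\cF_j)_j$ is an analytic function of $(a,\Theta,\mu)$ on an open subset of $\R^N\times C([0,1])^{2N}$. We will solve $\cF=0$ in this space. Analyticity of the solutions will come from the following description of $\cF_j$ by an ordinary differential equation.

Fix $j$. For $z=(z_i)_{i\ne j}\in C([0,1];\R^3)^{N-1}$ and $\eta\in\R$, let $y^i$ solve
\[
\frac{dy^i}{dt}=\Phi(z_i(t),y^i),\qquad y^i(0)=(\eta,a_j,0).
\]
On the open set where these solutions exist for $0\le t\le1$, define
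\[
H_j(z,\eta)=(\Phi(y^i,z_i))_{i\ne j},\qquad G_j(z,\eta)=n(\eta)-\sum_{i\ne j}y^i_3(1)k_i.
\]
These maps are analytic in $(z,\eta,a_j)$, and $G_j$ does not depend on $a_j$. If $z(r)=(Y_i(\cdot,r))_{i\ne j}$ is formed from the solutions with data \eqref{eq:pair}, then
\begin{equation}\label{eq:ode}
\frac{dz}{dr}=H_j(z,\Theta_j),\qquad \cF_j=\mu_jk_j-G_j(z,\Theta_j).
\end{equation}

\begin{definition}
A periodic configuration is \emph{regular} if
\begin{enumerate}
\item[(R1)] $\det\big(k_j,\partial_\eta G_j(z(r),\Theta_j(r))\big)\ne0$ for all $j$ and $r\in[0,1]$;
\item[(R2)] the derivative of $\cF$ in $(\Theta,\mu)$ is an isomorphism of $C([0,1])^{2N}$.
\end{enumerate}
\end{definition}

The empty configuration, whose metric is $|dx|^2$, is regular. The central step of the construction is the next result.

\begin{prop}\label{prop:opening}
Let a regular positive periodic configuration with $N$ indices be given. For $N<l\le N'$ choose $k_l,f_l,\kappa_l$ as in the definition of a configuration, with $k_1,\dots,k_{N'}$ pairwise nonparallel. Choose also $\bar a_l>0$ and $\lambda_l\in\Lambda$ such that $P'(\lambda_l)$ is a positive multiple of $k_l$.

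Then for small $|\eps|$ there are regular periodic configurations with $N'$ indices, with $a_1,\dots,a_N$ unchanged and $a_l=\eps\bar a_l$. The functions $\theta_j,u_j,\varphi_j$ and the metric are jointly analytic in $\eps$ and their variables. At $\eps=0$ the metric and the components with $j\le N$ are the given ones, and $\theta_l=\vartheta(\cdot,\lambda_l)$.
\end{prop}

Such $\lambda_l$ always exist, by Proposition \ref{prop:dynamics}(2) and $P(\lambda+\pi)=-P(\lambda)$.

\begin{proof}
\emph{Step 1: the case $\eps=0$.} Take constant data $\Theta_l=\lambda$ near $\lambda_l$ and $\mu_l=\mu>0$. Then $(\theta_l,u_l)=(\vartheta(\cdot,\lambda),0)$ extends the given solution of \eqref{eq:GT}. The new angles are distinct modulo $\pi$, since the $k_l$ are not parallel. As $u_l=0$, no component with index $j\ne l$ depends on $\varphi_l$ or on the $l$th data, and $M_{lj}=0$. In particular $\cF_j=0$ for $j\le N$.

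For $i\le N$, equation \eqref{eq:w} can be written as
\begin{equation}\label{eq:passive}
\partial_i(e^\sigma Jw_l)=e^\sigma J\,b_i'(\theta_l).
\end{equation}
The right side is a multiple of $w_i$ and is independent of $\varphi_l$. Since $e^\sigma J=1$ on the $l$th axis, it follows that $e^\sigma J\,\partial w_l/\partial\varphi_l=\mu$. The function $Z(x,\cdot)$ also satisfies \eqref{eq:passive}, and its first $N$ components vanish when $\varphi_i=\varphi_i(x)$ for $i\le N$. After this substitution we therefore have
\begin{equation}\label{eq:Zl}
e^\sigma JZ_l=\mu\varphi_l-\psi(x),\qquad d\psi=e^\sigma Jn(\vartheta)\cdot dx=p_\lambda'.
\end{equation}

Next apply \eqref{eq:passive} to $\Delta^\gamma$, whose first $N$ components vanish identically. By Lemma \ref{lem:monodromy} we get $e^\sigma J\Delta_l^\gamma=\gamma\cdot(\mu k_l-G_l(z,\lambda))$, where $z$ is independent of $r$. On the other hand, \eqref{eq:Zl} gives $e^\sigma J\Delta_l^\gamma=\gamma\cdot(\mu k_l-P'(\lambda))$. Hence
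\begin{equation}\label{eq:GP}
G_l(z,\lambda)=P'(\lambda)\qquad\text{for $\lambda$ near $\lambda_l$.}
\end{equation}

Now set $\lambda=\lambda_l$ and define $\mu$ by $P'(\lambda_l)=\mu k_l$. Then $\cF=0$, and the choice $\varphi_l=\psi/\mu$ makes the configuration periodic. Condition (R1) for the index $l$ follows from \eqref{eq:GP} and \eqref{eq:twist}. The derivative of $\cF$ is block triangular. Its diagonal blocks are the old derivative and the pointwise maps
\[
(\dot\Theta_l,\dot\mu_l)\mapsto\dot\mu_lk_l-\dot\Theta_lP''(\lambda_l),
\]
which are invertible by \eqref{eq:twist}. So (R2) holds as well.

\emph{Step 2: perturbation.} The implicit function theorem gives a solution $(\Theta,\mu)$ of $\cF=0$ which is an analytic function of $\eps$ with values in $C([0,1])^{2N'}$. Conditions (R1) and (R2) persist for small $\eps$.

Fix $j$. By (R1), the equation $\det(k_j,G_j(z,\Theta_j))=0$ expresses $\Theta_j$ as an analytic function of $z$ near each point of the trajectory $z(r)$. Thus \eqref{eq:ode} is locally an analytic differential equation for $z$ in a Banach space. Its right side and its initial value $z(0)$ are analytic in $\eps$. Covering $[0,1]$ by finitely many intervals, we find that $z$ is jointly analytic in $(\eps,r)$. The same then holds for $\Theta_j$ and $\mu_j$.

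By Lemma \ref{lem:darboux}, the solution of \eqref{eq:GT} on $Q$ exists and is analytic in $(\eps,s)$, and $Z$ is analytic in $(\eps,x,\varphi)$. By Lemma \ref{lem:monodromy}, $Z$ is invariant under $\Gamma$. At $\eps=0$ its Jacobian in $\varphi$ is invertible along the graph of $\varphi(x)$, which is compact modulo $\Gamma$. The implicit function theorem gives a unique nearby solution $\varphi(\eps,x)$ of $Z=0$. It is analytic, it is equivariant by uniqueness, and the inequalities $\partial Z_j/\partial\varphi_j>0$ persist.
\end{proof}

To start near a Liouville metric which is not flat, we need one more fact.

\begin{lemma}\label{lem:liouville}
Up to a constant factor, every smooth Liouville metric $g_0$ is a $C^\infty$ limit of metrics of regular positive periodic configurations, with Morse functions $f_j$ and with $\{k_j^\perp\}=\cC(g_0)$.
\end{lemma}

\begin{proof}
Each nonconstant $U_j$ is a $1$-periodic function of $k_j\cdot x$ for some primitive $k_j\in\Gamma^*$. The direction $k_j^\perp$ is a corner of $g_0$, since the shortest loops in this direction lie where $U_j$ is minimal. Approximate these $U_j$ by analytic Morse functions.

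Suppose that both are nonconstant. Up to a constant, the conformal factor is then
\[
e^{2\sigma}=e^{2a_1s_1}+e^{2a_2s_2}-1,\qquad s_j=f_j(k_j\cdot x-\kappa_j),
\]
with $a_j>0$, Morse functions $f_j$, and $k_1\perp k_2$. Define constants $\Theta_j,\mu_j$ by $\mu_jk_j=n(\Theta_j)$ and $\mu_j>0$. Then $\theta_j=\Theta_j$ and $u_j=\partial_j\sigma$ solve \eqref{eq:GT}, while \eqref{eq:w} reduces to $\partial_iw_j=0$. So $M_{ij}=0$, and the configuration is periodic with $\varphi_j=k_j\cdot x-\kappa_j$.

To check (R1), let $\Theta_j-\Theta_i\equiv\pm\pi/2$ modulo $2\pi$, and differentiate the equation for $y^i$ in $\eta$. This gives
\[
\partial_\eta y^i_1=W(t):=e^{\sigma(0,r)-\sigma(t,r)},\qquad
\frac{d}{dt}\partial_\eta y^i_3=\mp\mu_i(t+\kappa_i)W'(t).
\]
Since $W(0)=W(1)=1$ and $\mu_ik_i=\pm v(\Theta_j)$, integration by parts yields
\[
\partial_\eta G_j=-v(\Theta_j)\int_0^1W\,dt .
\]
This proves (R1), for all $a_1,a_2\ge0$.

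By \eqref{eq:ode}, the derivative of $\cF_j$ is
\[
\dot\mu_jk_j-\dot\Theta_j\,\partial_\eta G_j-(\partial_zG_j)\dot z.
\]
The first two terms define an invertible operator by (R1). The last term is compact by the Arzel\`a--Ascoli theorem, because the linearization of \eqref{eq:ode} bounds $\dot z$ in $C^1$ with respect to $r$.

Replace $a$ by $\tau a$ with $\tau\ge0$. We obtain an analytic family of operators of this form, and the compact term vanishes at $\tau=0$. By the analytic Fredholm theorem, (R2) holds outside a discrete set of $\tau$. In particular it holds for values of $\tau$ arbitrarily close to $1$.

If only $U_1$ is nonconstant, take $N=1$. Then $\cF_1=\mu_1k_1-n(\Theta_1)$ and regularity is immediate. If $g_0$ is flat, take $N=0$. In all cases $g_0$ has no further corners, by Proposition \ref{prop:dynamics}(3) and the continuity of $D_h$.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

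\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $R$ is nonempty, since a flat metric has the Morse--Bott integral $\cos\theta$. After scaling $g_0$, start with a configuration given by Lemma \ref{lem:liouville}. To \emph{open} a direction $k_l^\perp$ will mean to apply Proposition \ref{prop:opening} with $f_l(t)=\sin^2\pi t$ and a small $\eps>0$. This changes the metric arbitrarily little in $C^\infty$ and produces another regular positive periodic configuration. If $R$ is finite, we open the missing directions and apply Proposition \ref{prop:dynamics}.

Let $R$ be infinite. Fix an enumeration of $R$ and a countable base $O_1,O_2,\dots$ of nonempty open sets in $ST$. At step $m$ we open the first direction of $R$ which is not yet a corner. We then construct a smooth first integral $F_m$ which is not constant on $O_m$, as follows.

\begin{enumerate}
\item[(i)] Suppose that $O_m$ meets the part $\{q_j>0\}$ of a zone. Set $F_m=\chi(q_j)$ on that zone and $F_m=0$ elsewhere, for a suitable $\chi\in C_c^\infty((0,2))$.
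\item[(ii)] Otherwise $O_m$ meets $T_\lambda$ for all $\lambda$ in a short open interval $\Lambda_m$, because the sets $\{q_j=0\}$ are nowhere dense. By \eqref{eq:twist}, the directions $P'(\lambda)^\perp$ for $\lambda\in\Lambda_m$ fill an open arc $I_m$. Suppose that $I_m$ contains a direction of $R$ which is not yet a corner. Open it, using $\lambda_l\in\Lambda_m$. For small $\eps$ the set $O_m$ contains a point with $\theta=\theta_l$ and $q_l=s_l>0$, and we proceed as in (i).
\item[(iii)] Suppose finally that $I_m$ contains no such direction. Set $F_m=\chi(\lambda)$ on the tori $T_\lambda$ with $\lambda\in\Lambda_m$, and $F_m=0$ elsewhere, for a nonzero $\chi\in C_c^\infty(\Lambda_m)$.
\end{enumerate}

At each later opening we redefine $F_m$ by the same formula. The new function tends to the old one in $C^\infty(ST)$ as $\eps\to0$. In cases (i) and (ii) this holds because $q_j$ is defined by the flow of $\tilde L_j$, which is smooth in $\eps$. In case (iii) we always take $\eps$ so small that $\operatorname{supp}\chi\subset\Lambda$ and $P'(\lambda)^\perp\in I_m$ on $\operatorname{supp}\chi$. The leaves used in later openings then have labels outside $\operatorname{supp}\chi+\pi\Z$, so the leaves with labels in $\operatorname{supp}\chi$ depend smoothly on $\eps$.

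We can therefore choose the successive values of $\eps$ so small that the following hold. The metrics converge in $C^\infty$ to a metric $g$ in the given neighborhood of $g_0$. Each $F_m$ converges in $C^\infty$. The oscillation of $F_m$ on $O_m$, and $D_h$ for each corner $\R h$, stay above half of their first positive values.

It follows that $D_h(g)>0$ if $\R h\in R$. If $\R h\notin R$, then $D_h$ vanishes at every step, and so $D_h(g)=0$. Thus $\cC(g)=R$.

In the Fr\'echet space of smooth first integrals of $g$, those which are constant on $O_m$ form a closed subspace. It is proper, since it does not contain the limit of $F_m$. By Baire's theorem some integral is constant on no $O_m$. Its differential is nonzero on an open dense set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tangent}]
Group the Fourier modes of $V$ according to the line through $0$ which contains them. This gives
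\[
V(x)=V_0+\sum_l\bar a_lf_l(k_l\cdot x-\kappa_l),
\]
with $V_0$ constant, $\bar a_l>0$, and $k_l,f_l$ as in a configuration. Apply Proposition \ref{prop:opening} to the empty configuration, for which $P'(\lambda)=n(\lambda)$. At $\eps=0$ one has $\varphi_l=k_l\cdot x-\kappa_l$, and \eqref{eq:GT} gives $u_l=\eps\bar a_l+O(\eps^2)$. Hence
\[
\sigma_\eps:=\eps V_0+\sigma(s(x))=\eps V+O(\eps^2),
\]
and Proposition \ref{prop:dynamics}(1) applies for $\eps>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonanalytic}]
Starting from the empty configuration, open two nonorthogonal directions, with $f_j(t)=\sin^2\pi t$ and $\kappa_j=0$. The metric is analytic and Bott integrable. For small $\eps$ and suitable choices of signs we have $\theta_1<\theta_2<\theta_1+\pi/2$ on $Q$. Also $\varphi(0)=0$, since $Z(0,0)=0$. Put $\alpha_j=\theta_j(0)$.

Orient $C_1$ by $v(\theta_1)$, and let $A(\lambda)=\int_{C_1}p_\lambda$. Then
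\[
A=\int_{C_1}e^\sigma\cos(\vartheta-\theta_1)\,|dx|,\qquad
A'=-\int_{C_1}e^\sigma J\sin(\vartheta-\theta_1)\,|dx|.
\]
So $A'>0$ on $(\alpha_2-\pi,\alpha_1)$ and $A'<0$ on $(\alpha_1,\alpha_2)$. Both one-sided limits of $A$ at $\alpha_1$ equal the length of $C_1$. The function $A$ is positive on the second interval. For small $\eps$ it takes negative values on the first, whose length exceeds $\pi/2$. Therefore $A\circ\iota=A$ defines an analytic map
\[
\iota:(\alpha_1,\alpha_2)\to(\alpha_2-\pi,\alpha_1),
\]
and its limit $\lambda_*$ at $\alpha_2$ is an interior point of the target interval.

Suppose that $F$ is a nonconstant analytic first integral. By \eqref{eq:twist}, $P'(\lambda)^\perp$ is irrational for a dense set of $\lambda$, and for these the orbits in $T_\lambda$ are dense. Hence $F$ is constant on every $T_\lambda$, with value $F_0(\lambda):=F(0,\lambda)$. The function $F_0$ is analytic on $\R$ and nonconstant.

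We claim that $F_0\circ\iota=F_0$. The functions $F(x,\theta_1^\pm(s(x),c))$ are analytic on the connected set $\{-\delta<c<s_1(x)\}$. They are independent of $x$ for $c<0$, hence for all $c$, and we denote them by $F^\pm(c)$. Let $A^\pm(c)$ be the integrals over $\{\varphi_1=1/2\}$ of the closed forms $e^\sigma v(\theta_1^\pm(s(x),c))\cdot dx$. These are also analytic in $c$.

For $0<c<1$ the two graphs $\theta_1^\pm$ coincide over the boundary of the annulus $\{s_1>c\}$. So $F^+=F^-$ and $A^+=A^-$ for these $c$, and by analyticity also for $c<0$. This says that $F_0\circ\iota=F_0$ near $\alpha_1$, and the claim follows by analytic continuation.

Let $\xi=\alpha_2-\lambda\downarrow0$, and write $\asymp$ for equality up to factors bounded above and below by positive constants. Comparing the orders of vanishing of $F_0-F_0(\alpha_2)$ at $\alpha_2$ and at $\lambda_*$, we get $|\iota(\lambda)-\lambda_*|\asymp\xi^\nu$ for some $\nu>0$. Since $A'(\lambda_*)\ne0$, it follows that
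\begin{equation}\label{eq:power}
A(\lambda)-A(\alpha_2-)\asymp\xi^\nu .
\end{equation}

On the other hand, along the leaf $\lambda$ we have $q_2=q_2(0,\lambda)\asymp-\xi^2$. By Proposition \ref{prop:leaves}(2) and compactness, $|\partial_\theta q_2|\asymp(s_2-q_2)^{1/2}$ there. Differentiating $q_2(s,\vartheta(s,\lambda))=q_2(0,\lambda)$ in $\lambda$ gives
\[
J\asymp\frac{\xi}{(\sin^2\pi\varphi_2+\xi^2)^{1/2}} .
\]
By \eqref{eq:dphi}, $\varphi_2$ is a regular parameter on $C_1$. Also $\sin(\vartheta-\theta_1)\asymp1$. Thus $|A'|\asymp\xi\log(1/\xi)$, and
\[
A(\lambda)-A(\alpha_2-)\asymp\xi^2\log(1/\xi).
\]
This contradicts \eqref{eq:power}.
\end{proof}

\end{document}
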